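\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheoremstyle{citing}{3pt}{3pt}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{citing}{}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{miniremark}[theorem]{}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Hm}{\mathscr{H}}
\newcommand{\Lm}{\mathscr{L}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\vol}[1]{\boldsymbol{\alpha}(#1)}
\newcommand{\restrict}{\mathop{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\dist}{dist}
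\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\discr}{discr}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\Bdry}{Bdry}

\begin{document}

\title{Sharp lower bounds on mean curvature integrals of varifolds in
arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $2\le m<n$, round spheres are shown to be the only minimisers of
$\int|H|^m$ among nonzero $m$ dimensional varifolds in $\R^n$ with finite
mass, density at least one, and absolutely continuous first variation. The
codimension is arbitrary and integrality is not assumed. Among integral
varifolds of given mass, spheres also minimise $\int|H|^p$ for all $p$ above an
explicit number which is at most $e^{1/2}$ and tends to $1$ as $m\to\infty$ in
fixed codimension.

The proofs rest on a Jacobian estimate for optimal transport onto a
rectifiable varifold. The same estimate gives the area formula for the
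generalised Gauss map in every codimension, and the second order rectifiability
of every rectifiable varifold with locally bounded first variation.
\end{abstract}

\section*{Introduction}

\subsection*{Overview}
Let $\sigma_m$ be the area of the unit $m$ sphere. By theorems of Fenchel,
Willmore, and Chen, see \cite{Chen}, the mean curvature vector $H$ of a closed
$m$ dimensional submanifold of $\R^n$ satisfies $\int|H|^m\ge m^m\sigma_m$.
Menne \cite[24.1]{Menne} extended this to compactly supported integral
varifolds with $2\le m=n-1$. He deduced it from an area formula for the
generalised Gauss map, \cite[23.1]{Menne}, proved under the same restriction on
the codimension.

In this paper the restriction on the codimension and the integrality are
removed from both theorems, and the case of equality is determined. For
integral varifolds the exponent is moreover lowered from $m$ to a number
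below~$2$.

\subsection*{Description of results}
\subsubsection*{Hypotheses}
The following conditions are used throughout; see Section \ref{sec:notation}
for the symbols.
\begin{citing}[General hypothesis]
The integers $m$ and $n$ satisfy $1\le m<n$, the set $U\subset\R^n$ is open,
$V$ is a rectifiable $m$ varifold in $U$, and $\|\delta V\|$ is a Radon
measure.
\end{citing}
\begin{citing}[Density hypothesis]
The density of $\|V\|$ is at least $1$ almost everywhere.
\end{citing}
\begin{citing}[Absolute continuity hypothesis]
Every $\|V\|$ null set is $\|\delta V\|$ null.
\end{citing}
Write $H$ for the generalised mean curvature vector, $H^\perp$ for its normal
part, and $\Sigma$ for the set where the density is positive and finite.

\subsubsection*{The critical power}
\begin{citing}[Lower bound, critical power, see \ref{thm:critical} and
\ref{thm:main}]
Suppose $V$ satisfies the general and the absolute continuity hypothesis with
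$U=\R^n$, $0<\|V\|(\R^n)<\infty$, and $\int_\Sigma|H|^m\ud\Hm^m<\infty$.

Then
\[ m^m\sigma_m\le\int_\Sigma|H^\perp|^m\ud\Hm^m. \]
Under the density hypothesis it follows that $m^m\sigma_m\le\int|H|^m\ud\|V\|$,
and for $m\ge2$ equality holds exactly for round spheres of multiplicity one.
\end{citing}
Besides Menne's theorem, the case of integral varifolds with $m=2$ is known
from the monotonicity identity, see Kuwert and Sch\"atzle
\cite[Appendix A]{KS}. Sharp bounds for varifolds of bounded mean curvature in
arbitrary codimension are due to Almgren \cite{Almgren} and Santilli
\cite{San20}.

\subsubsection*{Subcritical powers}
For $2\le m<n$ let
\[ p_\ast=\inf\big\{e^{1/2},(4m)^{(l-1)/(2m)}\big\},\quad\text{where
$l=\sup\{2,n-m\}$}. \]
Thus $p_\ast<1.65$ always, and $p_\ast=1+O(m^{-1}\log m)$ in fixed codimension.
\begin{citing}[Lower bound, subcritical powers, see \ref{thm:main}]
Suppose $V$ satisfies all three hypotheses with $U=\R^n$, $m\ge2$,
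$0<\|V\|(\R^n)<\infty$, $H=H^\perp$ almost everywhere, and
$p_\ast\le p<\infty$.

Then
\[ m^p\sigma_m^{p/m}\,\|V\|(\R^n)^{1-p/m}\le\int|H|^p\ud\|V\|. \]
For $p>p_\ast$, equality holds exactly for round spheres of multiplicity one.
\end{citing}
Integral varifolds satisfy $H=H^\perp$ by Brakke \cite[5.8]{Brakke}. By
H\"older's inequality the statement becomes stronger as $p$ decreases. For
smooth submanifolds, Case and Mengesha \cite{CM} recently obtained the range
$p\ge2$; as they note, in codimension at most four this also follows from Han
and Xu \cite{HX}. For closed embedded surfaces in $\R^3$ the case $p=1$ has
just been settled by Li and Li \cite{LL}, see also \cite{MW}. Without convexity
type assumptions, the range $p<2$ appears to be new even for smooth
submanifolds whenever $n>3$.

\subsubsection*{Structural results}
\begin{citing}[Second order rectifiability, see \ref{cor:c2}]
If $V$ satisfies the general hypothesis, then countably many $m$ dimensional
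submanifolds of class $2$ cover $\|V\|$ almost all of $U$.
\end{citing}
This was known for integral varifolds by Menne \cite{Men13}, and under a lower
density bound for bounded mean curvature by Santilli \cite{San21}. It shows
that the assumption of second order rectifiability in Santilli's isoperimetric
inequality \cite{San26} is redundant.
\begin{citing}[Area formula for the Gauss map, see \ref{thm:lusin} and
\ref{thm:area}]
Suppose $V$ satisfies all three hypotheses and $|H|^m$ is locally $\|V\|$
summable.

Then the part of the generalised unit normal bundle of $\spt\|V\|$ lying over a
$\|V\|$ null set is $\Hm^{n-1}$ null, and the classical area formula for the
Gauss map holds on this bundle.
\end{citing}
The closest earlier results are \cite[23.1]{Menne}, for integral varifolds of
codimension one, and \cite{San20}, for bounded mean curvature.

\subsubsection*{Method}
Brendle and Eichmair \cite{BE} derived Brendle's isoperimetric inequality
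\cite{Brendle} by optimal transport. Gaudet \cite{Gaudet}, Tsiamis
\cite{Tsiamis}, and Santilli \cite{San26} carried this approach over to
varifolds which are integral or already known to be rectifiable of second
order. Here no second order structure is presupposed: the Jacobian of the
transport map is estimated by the mean value inequality at a single point. The
density transported onto the varifold is then chosen as a function of $H$.

\subsection*{Possible lines of further study}
\paragraph{Exponents near one.}
The complete statement would be the subcritical bound for all $p\ge1$. This is
neither proved nor disproved here. For $p=1$ it includes Minkowski's inequality
for all mean convex hypersurfaces, which seems to be open for $m\ge3$. See
\ref{rem:hyp} for an obstacle.
\paragraph{Tangential mean curvature.}
Whether the condition $H=H^\perp$ is needed for $p<m$ is also left undecided.

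\subsection*{Organisation of the paper}
Section \ref{sec:notation} fixes the notation. Sections \ref{sec:convex} and
\ref{sec:transport} lead to the Jacobian estimate. It is applied to the Gauss
map in Section \ref{sec:gauss} and to the critical power in Section
\ref{sec:critical}. Section \ref{sec:moments} prepares the treatment of
subcritical powers and of equality in Section \ref{sec:main}.

\section{Notation}\label{sec:notation}
Terminology is that of \cite{Federer} and \cite{Allard}. Open and closed balls
are written $\mathbf U(a,r)$ and $\B(a,r)$, inner products $x\bullet y$, and
positive parts $t^+$. Moreover $\vol m=\Lm^m(\B(0,1))$ and
$\sigma_j=\Hm^j(\Sph^j)$. The subdifferential and the Legendre transform of a
convex function $u$ are $\partial u$ and $u^\ast$. The $L^p$ norm of $f$ with
respect to a measure $\mu$ is $\mu_{(p)}(f)$.

Under the general hypothesis, put
\[ k=n-m,\quad\mu=\|V\|,\quad\theta=\boldsymbol\Theta^m(\mu,\cdot),\quad
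\Sigma=\{x:0<\theta(x)<\infty\}. \]
The set $\Sigma$ is countably $(\Hm^m,m)$ rectifiable and
$\mu=\theta\,\Hm^m\restrict\Sigma$, see \cite[3.5]{Allard}. The approximate
tangent plane at $x$ is identified with the orthogonal projection $S(x)$ onto
it. Let $\omega$ be the vector valued Radon measure with
$\delta V(X)=-\int X\bullet\mathrm d\omega$. Then $H$ is the density of
$\omega$ with respect to $\mu$, and $H^\perp=H-S(H)$. The absolute continuity
hypothesis means that $\omega=H\mu$.

Integrating $(y_1^+)^me^{-|y|^2}$ over $\R^k$ in Cartesian and in polar
coordinates gives
\begin{equation}\label{eq:kappa}
\kappa:=\int_{\Sph^{k-1}}(y_1^+)^m\ud\Hm^{k-1}y=\sigma_{n-1}/\sigma_m.
\end{equation}

\section{Convex functions on varifolds}\label{sec:convex}
This section compares the Laplacian of a convex function along $V$ with the
paraboloids touching the function from below, see \ref{thm:touch}.

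\begin{miniremark}
Assume the general hypothesis. To a smooth function $f:\R^n\to\R$ associate the
signed Radon measure over $U$
\[ \Delta f=\trace(S\circ D^2f)\,\mu+\nabla f\bullet\omega, \]
which is supported in $\spt\mu$. Evaluating $\delta V$ at $\zeta\nabla f$ gives
\begin{equation}\label{eq:parts}
\int\zeta\ud\Delta f=-\int S(\nabla\zeta)\bullet\nabla f\ud\mu
\end{equation}
for $\zeta$ of class $1$ with compact support in $U$. For smooth
$\Phi:\R\to\R$,
\begin{equation}\label{eq:chain}
\Delta(\Phi\circ f)=(\Phi'\circ f)\,\Delta f+(\Phi''\circ f)|S(\nabla f)|^2\mu.
\end{equation}
\end{miniremark}

\begin{lemma}\label{lem:laplace}
Suppose $V$ satisfies the general hypothesis, $u:\R^n\to\R$ is convex and
Lipschitzian, and $u_i$ is a sequence of standard mollifications of $u$.

Then the measures $\Delta u_i$ are locally uniformly bounded and converge
weakly to a signed Radon measure $\Delta u$. Its density $g$ with respect to
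$\mu$ has the following properties if the absolute continuity hypothesis holds.
\begin{enumerate}
\item\label{it:sing} $\Delta u\ge g\mu$ and $g\ge-(\Lip u)|H|$.
\item\label{it:total} If $U=\R^n$, $\mu(\R^n)<\infty$, and the negative part of
$g$ is $\mu$ summable, then $\int g\ud\mu\le0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The measures $\Delta u_i+(\Lip u)\|\delta V\|$ are nonnegative by convexity.
For test functions $\zeta$, \eqref{eq:parts} gives
$\int\zeta\ud\Delta u_i=\int u_i\ud\Delta\zeta\to\int u\ud\Delta\zeta$.
Nonnegative measures which converge as distributions are locally uniformly
bounded and converge weakly. This proves the first assertion and
$\Delta u\ge-(\Lip u)\|\delta V\|$, whence (\ref{it:sing}). By
(\ref{it:sing}) and \eqref{eq:parts},
\[ \int\zeta g\ud\mu\le\int\zeta\ud\Delta u\le(\Lip u)\int|\nabla\zeta|\ud\mu
\quad\text{for test functions $\zeta\ge0$}. \]
Letting $\zeta\uparrow1$ with $\sup|\nabla\zeta|\to0$ yields (\ref{it:total}).
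\end{proof}
\begin{remark}
The measure $\Delta u$ is also used in \cite{Gaudet,San26}, where $g$ is
identified by means of second order rectifiability. The next theorem replaces
that identification. Its proof is a variant of the mean value inequality of
\cite[7.5]{Allard} and \cite{MS73}.
\end{remark}

\begin{theorem}\label{thm:touch}
Suppose $V$ satisfies the general hypothesis, and $u$ and $g$ are as in
\ref{lem:laplace}.

Then $\mu$ almost every $x$ has the following two properties.
\begin{enumerate}
\item\label{it:trace} If $\xi\in\partial u(x)$, $B$ is a nonnegative symmetric
endomorphism of $\R^n$, and
\[ u(z)\ge u(x)+\xi\bullet(z-x)+\tfrac12B(z-x)\bullet(z-x)\quad\text{for $z$
near $x$}, \]
then $\trace(S(x)\circ B)\le(g(x)-H(x)\bullet\xi)^+$.
\item\label{it:fibre} $\partial u(x)\subset a+\ker S(x)$ for some $a\in S(x)$.
\end{enumerate}
\end{theorem}
\begin{proof}
At $\mu$ almost every $x\in\Sigma$, the rescalings of $\mu$ about $x$ converge
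weakly to $\theta(x)\Hm^m\restrict S(x)$, and the total variations of
$\omega-H(x)\mu$ and $\Delta u-g(x)\mu$ on $\B(x,s)$ are $o(s^m)$ as
$s\to0+$. Fix such a point, assume $x=0$, and write $P=S(0)$.

To prove (\ref{it:trace}), let $\lambda=g(0)-H(0)\bullet\xi$ and
\[ w(z)=u(z)-u(0)-\xi\bullet z,\qquad w_i(z)=u_i(z)-u(0)-\xi\bullet z. \]
These functions are nonnegative, $w_i\to w$ uniformly, and $\Delta w_i$
converges weakly to $\Delta w=\Delta u-\xi\bullet\omega$. Moreover,
\begin{equation}\label{eq:small}
\|\Delta w-\lambda\mu\|(\B(0,s))=o(s^m),\qquad\|\delta V\|(\B(0,s))=O(s^m).
\end{equation}
Define
\[ \chi(z)=((1-|z|^2)^+)^2,\qquad\eta(z)=\tfrac16((1-|z|^2)^+)^3, \]
and $\chi_s(z)=\chi(z/s)$, $\eta_s(z)=\eta(z/s)$, so that
$\chi_s(z)z=-s^2\nabla\eta_s(z)$. Let $I(f,s)=s^{-m}\int f\chi_s\ud\mu$.

Suppose $f\ge0$ is smooth and bounded, $s$ is small, and
$X(z)=f(z)\chi_s(z)z$. As $\nabla\chi_s(z)$ is a nonpositive multiple of $z$,
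one has $S(\nabla\chi_s)\bullet z\ge\nabla\chi_s\bullet z$. Therefore, by
\eqref{eq:parts},
\begin{align*}
\delta V(X)&\ge\int f\,(m\chi_s+\nabla\chi_s\bullet z)\ud\mu
-s^2\int S(\nabla\eta_s)\bullet\nabla f\ud\mu\\
&=-s^{m+1}\partial_sI(f,s)+s^2\int\eta_s\ud\Delta f,
\end{align*}
and consequently
\begin{equation}\label{eq:mono}
-\partial_sI(f,s)\le s^{-m}\|\delta V\|(\B(0,s))\sup f
-s^{1-m}\int\eta_s\ud\Delta f.
\end{equation}

Fix $0<L<\infty$. For small $r>0$ apply \eqref{eq:mono} to
$f_i=Lr^2\exp(-w_i/(Lr^2))$. Here $0\le f_i\le Lr^2$, and
$-\Delta f_i\le\exp(-w_i/(Lr^2))\Delta w_i$ by \eqref{eq:chain}. Integrate over
$t<s<r$, let $i\to\infty$, and then let $t\to0+$. With
$f=Lr^2\exp(-w/(Lr^2))$, this gives
\begin{align*}
&Lr^2\theta(0)\int_P\chi\ud\Hm^m-I(f,r)\\
&\qquad\le\int_0^r\Big(Lr^2s^{-m}\|\delta V\|(\B(0,s))
+s^{1-m}\int\eta_s\ud(\Delta w)^+\Big)\ud s\\
&\qquad\le\tfrac12r^2\lambda^+\theta(0)\int_P\eta\ud\Hm^m+o(r^2)
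\end{align*}
as $r\to0+$, by \eqref{eq:small}. Since $w(z)\ge\frac12B(z)\bullet z$ near $0$,
\[ \limsup_{r\to0+}r^{-2}I(f,r)\le\theta(0)\int_P
Le^{-B(z)\bullet z/(2L)}\chi(z)\ud\Hm^mz. \]
It follows that
\[ \int_PL\big(1-e^{-B(z)\bullet z/(2L)}\big)\chi(z)\ud\Hm^mz
\le\tfrac12\lambda^+\int_P\eta\ud\Hm^m. \]
As $L\to\infty$, the left side tends to
\[ -\tfrac12\int_PB(z)\bullet\nabla\eta(z)\ud\Hm^mz
=\tfrac12\trace(P\circ B)\int_P\eta\ud\Hm^m, \]
which proves (\ref{it:trace}).

If $\xi+e$ and $\xi-e$ belong to $\partial u(0)$, then $w(z)\ge|e\bullet z|$.
Hence (\ref{it:trace}) applies with $B(z)=j(e\bullet z)e$ for every $j>0$ and
gives $j|P(e)|^2\le\lambda^+$. Thus $P(e)=0$, and (\ref{it:fibre}) follows.
\end{proof}

\section{Optimal transport onto a varifold}\label{sec:transport}
The Jacobian estimate \ref{thm:jacobian} is the source of all later results.
Second order rectifiability follows from it at once, see \ref{cor:c2}.

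\begin{miniremark}\label{mini:tools}
Two theorems will be used.

By McCann \cite{McCann}, if two Borel probability measures on $\R^n$ are given
and the first is absolutely continuous, then the gradient of some convex
function $\R^n\to\R\cup\{\infty\}$ pushes the first onto the second.

By Alexandrov's theorem, see \cite[14.25]{Villani}, at almost every interior
point of its domain a convex function has a second order Taylor expansion, and
its gradient is differentiable relative to the set where it exists. The
differential is the nonnegative symmetric endomorphism occurring in the
expansion.
\end{miniremark}

\begin{theorem}\label{thm:jacobian}
Suppose $V$ satisfies the general hypothesis, $D\subset\R^n$ is compact,
$\rho:\R^n\to\R$ and $\phi:\Sigma\to\R$ are nonnegative Borel functions, $\rho$
vanishes outside $D$, and
\[ 0<\int\rho\ud\Lm^n=\int_\Sigma\phi\ud\Hm^m<\infty. \]

Then there is a convex Lipschitzian function $u:\R^n\to\R$ of the form
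\[ u(z)=\sup\{z\bullet\xi-v(\xi):\xi\in D\},\quad\text{with
$v:\R^n\to\R\cup\{\infty\}$}, \]
such that $T=\nabla u^\ast$ pushes $\rho\Lm^n$ onto $\phi\,\Hm^m\restrict\Sigma$
and, with $g$ as in \ref{lem:laplace},
\[ \phi(x)\le m^{-m}\int_{\partial u(x)}\rho(\xi)
\big((g(x)-H(x)\bullet\xi)^+\big)^m\ud\Hm^k\xi\quad\text{for $\mu$ almost all
$x$}. \]
\end{theorem}
\begin{proof}
By \ref{mini:tools} there is a lower semicontinuous convex function $v$ whose
gradient pushes $\rho\Lm^n$ onto $\phi\,\Hm^m\restrict\Sigma$. On $D$ it is
bounded below and not identically $\infty$. So the stated formula defines a
convex Lipschitzian function $u$. From $u\le v^\ast$ one gets $u^\ast\ge v$, and
clearly $u^\ast\le v$ on $D$. At $\rho\Lm^n$ almost every point, $u^\ast$ and
$v$ are therefore differentiable and touch, so that $T=\nabla v$ there.

Let $G\subset\Sigma$ be a Borel set of full $\mu$ measure on which
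\ref{thm:touch} holds. Choose a Borel set $F$ of full $\rho\Lm^n$ measure such
that $T[F]\subset G$ and Alexandrov's theorem applies to $u^\ast$ at each point
of $F$. Suppose $\xi\in F$, $x=T(\xi)$, $A=DT(\xi)$, and $\delta>0$. Then
$\xi\in\partial u(x)$ and, for small $y$,
\[ u^\ast(\xi+y)\le u^\ast(\xi)+x\bullet y+\tfrac12(A+\delta)(y)\bullet y. \]
Inserting $y=(A+\delta)^{-1}(z-x)$ into
$u(z)\ge z\bullet(\xi+y)-u^\ast(\xi+y)$ gives
\[ u(z)\ge u(x)+\xi\bullet(z-x)+\tfrac12(A+\delta)^{-1}(z-x)\bullet(z-x)
\quad\text{for $z$ near $x$}. \]
Let $a_1\ge\dots\ge a_n\ge0$ be the eigenvalues of $A$. The trace of a
symmetric endomorphism over an $m$ plane is at least the sum of its $m$
smallest eigenvalues. Hence \ref{thm:touch}\,(\ref{it:trace}) yields
\[ \sum_{i=1}^m(a_i+\delta)^{-1}\le(g(x)-H(x)\bullet\xi)^+. \]
Let $\delta\to0+$. The Jacobian $J(\xi)=\|\bigwedge_mA\|=a_1\cdots a_m$ is
then seen to be positive, and the inequality of arithmetic and geometric means
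gives
\begin{equation}\label{eq:J}
J(\xi)^{-1}\le m^{-m}\big((g(x)-H(x)\bullet\xi)^+\big)^m.
\end{equation}

The set $F$ is a countable union of sets on which $T$ is Lipschitzian, see
\cite[3.1.8]{Federer}, and $T$ maps it into the countably rectifiable set
$\Sigma$. For Borel sets $Z\subset\Sigma$, the coarea formula
\cite[3.2.22]{Federer} gives
\[ \int_Z\phi\ud\Hm^m=\int_{F\cap T^{-1}[Z]}\rho\ud\Lm^n
=\int_Z\int_{F\cap T^{-1}\{x\}}\rho J^{-1}\ud\Hm^k\ud\Hm^mx. \]
So $\phi(x)$ equals the inner integral for almost all $x$. Since
$T^{-1}\{x\}\subset\partial u(x)$, the conclusion follows from \eqref{eq:J}.
\end{proof}
\begin{remark}
For smooth submanifolds this type of estimate is due to Brendle and Eichmair
\cite{BE}. For varifolds which are rectifiable of second order and have a lower
density bound, Santilli \cite{San26} proves a corresponding identity.
\end{remark}

\begin{corollary}\label{cor:c2}
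Suppose $V$ satisfies the general hypothesis.

Then there are countably many $m$ dimensional submanifolds of $\R^n$ of class
$2$ whose union contains $\mu$ almost all of $U$.
\end{corollary}
\begin{proof}
Assume $V\ne0$. Apply \ref{thm:jacobian} with $\rho$ the characteristic
function of $\B(0,1)$ and with an everywhere positive $\phi$. Then
$\Hm^k(\partial u(x))>0$, hence $\dim\partial u(x)\ge k$, for $\mu$ almost all
$x$. By Alberti \cite[Theorem 1]{Alberti}, the set where the subdifferential of
a convex function on $\R^n$ has dimension at least $k$ is covered, up to an
$\Hm^{n-k}$ null set, by countably many $n-k$ dimensional submanifolds of
class~$2$.
\end{proof}
\begin{remark}
The idea of deriving second order rectifiability of varifolds from the size of
normal cones goes back to \cite{MS19,San21}.
\end{remark}

\section{The generalised Gauss map}\label{sec:gauss}
In this section transport onto a small neighbourhood of a null set is combined
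with a maximum principle. This gives the Lusin property \ref{thm:lusin} and the
area formula \ref{thm:area}.

\begin{miniremark}\label{mini:bundle}
Suppose $V$ satisfies the general, the density, and the absolute continuity
hypothesis, and $|H|^m$ is locally $\mu$ summable. Let $A=\spt\mu$ and
\[ N_s=\{(a,\nu)\in A\times\Sph^{n-1}:A\cap\mathbf U(a+s\nu,s)=\varnothing\},
\qquad N=\bigcup_{s>0}N_s. \]
For $Z\subset A$ write $N|Z=N\cap(Z\times\Sph^{n-1})$, and similarly $N_s|Z$.

By \ref{cor:c2} there are submanifolds $M_i$ of class $2$ and disjoint Borel
sets $A_i\subset\Sigma\cap M_i$ covering $\mu$ almost all of $U$, with
$\Tan(M_i,a)=S(a)\subset\Tan(A,a)$ for $a\in A_i$. For $a\in A_i$ let
$\mathbf b(a)$ be the second fundamental form of $M_i$ at $a$. Up to null sets,
$\mathbf b$ does not depend on these choices.
\end{miniremark}

\begin{theorem}\label{thm:lusin}
Suppose $V$, $A$, and $N$ are as in \ref{mini:bundle}, $Z\subset A$, and
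$\mu(Z)=0$.

Then $\Hm^{n-1}(N|Z)=0$.
\end{theorem}
\begin{proof}
Assume $Z$ is a Borel set. Let $C$ be the closure of $A$ in $\R^n$. Let $\pi$
be the nearest point projection onto $C$, defined where the nearest point is
unique. It is continuous and its domain is a Borel set.

First, \emph{it will be shown that $\Lm^n(\pi^{-1}[Z])=0$}. Otherwise there is
a compact $D\subset\pi^{-1}[Z]$ with $\Lm^n(D)>0$. Then $K=\pi[D]$ is a compact
$\mu$ null subset of $A$. Choose an open $W_0\supset K$ with compact closure in
$U$ and put
\[ R=\diam(D\cup W_0),\qquad\psi=\vol kR^k(1+R|H|)^m. \]
As $\psi$ is $\mu$ summable on $W_0$ and $\theta\ge1$, there is an open $W$
with $K\subset W\subset W_0$ and
\[ 0<\int_{\Sigma\cap W}\psi\ud\Hm^m<\Lm^n(D). \]
Apply \ref{thm:jacobian} with $\rho$ the characteristic function of $D$, with
$\phi=0$ outside $W$, and with $\phi=t\psi$ on $W$ for the appropriate $t>1$.
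Then
\begin{equation}\label{eq:subharmonic}
g(x)>m+H(x)\bullet x\quad\text{for $\mu$ almost all $x\in W$}.
\end{equation}
Indeed, the opposite inequality gives $g(x)-H(x)\bullet\xi\le m(1+R|H(x)|)$ for
$\xi\in D$. Also $\Hm^k(D\cap\partial u(x))\le\vol kR^k$ by
\ref{thm:touch}\,(\ref{it:fibre}). So \ref{thm:jacobian} would give
$\phi(x)\le\psi(x)$.

Let $w(z)=u(z)-|z|^2/2$ and $w_i(z)=u_i(z)-|z|^2/2$. The measures $\Delta w_i$
converge weakly to a measure $\tau$ supported in $A$, and
$\tau\ge(g-m-H\bullet z)\mu$ by \ref{lem:laplace}\,(\ref{it:sing}). The form of
$u$ shows that
\[ w(z)=\sup\{|\xi|^2/2-v(\xi)-|z-\xi|^2/2:\xi\in D\}. \]
By compactness of $D$ and uniqueness of nearest points, there is
$\varepsilon>0$ such that
\[ |z-\xi|^2\ge|\pi(\xi)-\xi|^2+2\varepsilon\quad\text{for $\xi\in D$ and
$z\in C\setminus W$}. \]
Hence $w\le b-\varepsilon$ on $C\setminus W$, where $b=\sup w[K]$.

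Choose a smooth nondecreasing $\Phi$ with $\Phi(t)=0$ for
$t\le b-\varepsilon/2$ and $\Phi(b)>0$. Choose a test function $\zeta\ge0$ on
$U$ with $\zeta=1$ on $W$. For large $i$, the function $\Phi\circ w_i$ vanishes
on $A\setminus W$, so \eqref{eq:parts} gives
\[ \int\zeta\,(\Phi\circ w_i)\ud\Delta w_i
=-\int\zeta\,(\Phi'\circ w_i)|S(\nabla w_i)|^2\ud\mu\le0. \]
In the limit, $\int_W\Phi\circ w\ud\tau\le0$. But $\Phi\circ w$ is positive
near some point of $K\subset\spt\mu$, so this contradicts
\eqref{eq:subharmonic}.

Now fix $s>0$. By the preceding assertion and \cite[2.10.25]{Federer}, there is
$0<t<s$ such that $\pi^{-1}[Z]\cap\{\xi:\dist(\xi,C)=t\}$ is $\Hm^{n-1}$ null.
The map $(a,\nu)\mapsto a+t\nu$ sends $N_s|Z$ into this set. If $(a,\nu)$ and
$(a',\nu')$ belong to $N_s$, then $2s\,\nu\bullet(a'-a)\le|a'-a|^2$ and
likewise with the roles reversed, whence
\[ \big((a'+t\nu')-(a+t\nu)\big)\bullet(a'-a)\ge(1-t/s)|a'-a|^2. \]
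So the map has a Lipschitzian inverse, and $\Hm^{n-1}(N_s|Z)=0$. Finally, $N$
is the union of the sets $N_{1/j}$ over positive integers $j$.
\end{proof}
\begin{remark}
For $m\ge2$ the exponent $m$ cannot be lowered. The boundary of a convex
circular cone in $\R^{m+1}$ has $|H|^p$ locally summable for every $p<m$, yet
the normals at its vertex form a set of positive measure.
\end{remark}

\begin{corollary}\label{thm:area}
Suppose $V$, $N$, and $\mathbf b$ are as in \ref{mini:bundle}, and $B$ is a
Borel subset of $N$.

Then
\begin{multline*}
\int_{\Sph^{n-1}}\Hm^0(\{a:(a,\nu)\in B\})\ud\Hm^{n-1}\nu\\
=\int_\Sigma\int_{\{\nu:(a,\nu)\in B\}}|\discr(\mathbf b(a)\bullet\nu)|
\ud\Hm^{k-1}\nu\ud\Hm^ma.
\end{multline*}
\end{corollary}
\begin{proof}
Let $Z=A\setminus\bigcup_iA_i$. If $B\subset N|Z$, both sides vanish by
\ref{thm:lusin}. If $(a,\nu)\in N|A_i$, then $\nu\bullet y\le0$ for
$y\in\Tan(A,a)$, so $\nu$ is normal to $M_i$ at $a$. For $B\subset N|A_i$ the
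assertion is therefore the classical area formula on the unit normal bundle of
$M_i$, see \cite[21.3\,(3)]{Menne}. Both sides are countably additive in $B$.
\end{proof}
\begin{remark}
The result \cite[19.11]{Menne} holds under the hypotheses of \ref{mini:bundle}.
Applied to each $M_i$, it shows that $A$ is twice differentiable at $\Hm^m$
almost all of its points, with second fundamental form $\mathbf b$ and
$\trace\mathbf b=H^\perp$. Thus \ref{thm:area} extends \cite[23.1]{Menne}, and
the deduction from \ref{thm:lusin} follows the one given there.
\end{remark}

\section{The critical power}\label{sec:critical}
The lower bound for the exponent $m$ is proved here without any assumption on
the density. Spreading $\rho$ over many scales makes the tangential part of $H$
negligible.

\begin{theorem}\label{thm:critical}
Suppose $V$ satisfies the general and the absolute continuity hypothesis with
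$U=\R^n$, $0<\mu(\R^n)<\infty$, and $\int_\Sigma|H|^m\ud\Hm^m<\infty$.

Then
\[ m^m\sigma_m\le\int_\Sigma|H^\perp|^m\ud\Hm^m. \]
\end{theorem}
\begin{proof}
Given $R>1$, let $\rho(\xi)=|\xi|^{-n}$ for $1\le|\xi|\le R$ and $\rho(\xi)=0$
otherwise, so that $\int\rho\ud\Lm^n=\sigma_{n-1}\log R$. Put
\[ \Gamma=m\int_{\R^k}(1+|y|^2)^{-(k+1)/2}\ud\Lm^ky,\qquad
\psi=m^{-m}\big(\kappa|H^\perp|^m\log R+\Gamma|H|^m\big). \]
Fix $x$ and $a\in S(x)$. For $y\in\ker S(x)$ the mean value theorem gives
\[ \big((-H\bullet(a+y))^+\big)^m\le\big((-H^\perp\bullet y)^+\big)^m
+m|H|^m|a||a+y|^{m-1}. \]
Multiply by $\rho(a+y)$ and integrate over $\ker S(x)$. The last term
contributes at most $\Gamma|H|^m$. By \eqref{eq:kappa} and the substitution
$r^2=|a|^2+t^2$, the other term contributes
\[ \kappa|H^\perp|^m\int_{\{t>0:\,1\le|a|^2+t^2\le R^2\}}
t^{n-1}(|a|^2+t^2)^{-n/2}\ud t\le\kappa|H^\perp|^m\int_1^Rr^{-1}\ud r. \]
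Therefore
\begin{equation}\label{eq:fibre}
m^{-m}\int_{a+\ker S(x)}\rho(\xi)\big((-H(x)\bullet\xi)^+\big)^m\ud\Hm^k\xi
\le\psi(x).
\end{equation}

Suppose that $\int_\Sigma\psi\ud\Hm^m<\sigma_{n-1}\log R$. Then
\ref{thm:jacobian} may be applied with some $\phi>\psi$. Together with
\ref{thm:touch}\,(\ref{it:fibre}) and \eqref{eq:fibre}, it gives $g>0$ almost
everywhere, contrary to \ref{lem:laplace}\,(\ref{it:total}). Hence
$\int_\Sigma\psi\ud\Hm^m\ge\sigma_{n-1}\log R$. Divide by $\log R$, let
$R\to\infty$, and use \eqref{eq:kappa}.
\end{proof}

\section{An inequality for spherical moments}\label{sec:moments}
This section contains the inequality of one variable on which the subcritical
case depends, see \ref{lem:moment}. Its hypotheses are verified in
\ref{lem:exponent}.

\begin{miniremark}\label{mini:moments}
Suppose $m\ge2$ and $k\ge2$ are integers. Let $\E$ denote the average over
$\Sph^{k-1}$ and $Y$ the first coordinate, whose distribution has density
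proportional to $(1-y^2)^{(k-3)/2}$ on $(-1,1)$. Define
\[ M_j=\frac{\Gamma(k/2)\,\Gamma((j+1)/2)}{2\pi^{1/2}\,\Gamma((j+k)/2)},\qquad
q_j=\frac{M_{j-1}M_{j+1}}{M_j^2},\qquad Q=\frac{M_m}{M_{m-1}^{m/(m-1)}}. \]
Then $M_0=1/2$, $M_j=\E(Y^+)^j$ for $j>0$, and $(m+k-2)M_m=(m-1)M_{m-2}$. For
$1<p<2$ put
\[ \alpha=\frac{m-p}{p(m-1)},\qquad\beta=1-\alpha=\frac{m(p-1)}{p(m-1)},\qquad
c=\frac{\alpha M_m}{M_{m-1}}. \]
Call $p$ \emph{admissible} if $\alpha Q\le1$ and $\alpha p\,q_{m-1}\le1$.
\end{miniremark}

\begin{lemma}\label{lem:moment}
Suppose $p$ is admissible and $0\le h<\infty$.

Then $\E\big((c(1-h^p)+hY)^+\big)^m\le(\alpha+\beta h^p)M_m$.
\end{lemma}
\begin{proof}
By continuity, assume $h>0$. The relation $z=c(h^{-1}-h^{p-1})$ is a decreasing
diffeomorphism from $\{h:h>0\}$ onto $\R$. Define
\[ f(z)=M_m^{-1}\,\E((z+Y)^+)^m,\qquad\Phi(z)=h^{-m}(\alpha+\beta h^p). \]
It must be shown that $f\le\Phi$. The function $f$ is of class $2$ and is
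positive exactly for $z>-1$.

Integration by parts gives $\E((1-Y^2)F'(Y))=(k-1)\E(YF(Y))$ for Lipschitzian
$F$. Taking $F(y)=((z+y)^+)^{m-1}$, one finds $\mathcal Lf=0$, where
\[ \mathcal Lf=(1-z^2)f''+(2m+k-3)zf'-m(m+k-2)f. \]
With $t=h^p$, and using $(m-p)\beta=m(p-1)\alpha$, one computes
\[ \Phi'=\frac{m\alpha}{c}h^{1-m},\qquad
\Phi''=\frac{m(m-1)\alpha\,h^{2-m}}{c^2(1+(p-1)t)},\qquad
z\Phi'-m\Phi=-mth^{-m}. \]
In particular $\Phi(0)=f(0)=1$ and $\Phi'(0)=f'(0)$. Moreover,
\begin{gather*}
\mathcal L\Phi=\frac{mth^{-m}}{1+(p-1)t}\,\Psi(t),\quad\text{where}\\
\Psi(t)=(m-1)\alpha\big(c^{-2}t^{2/p-1}+p(1-t)\big)-(m+k-2)(1+(p-1)t).
\end{gather*}
The function $\Psi$ is concave, $\Psi(0)=2-k-p<0$, and $\Psi(t)\to-\infty$ as
$t\to\infty$. The condition $\Psi(1)\ge0$ is equivalent to
$\alpha p\,q_{m-1}\le1$. Hence there are $z_-\le0\le z_+$ such that
$\mathcal L\Phi\ge0$ on $[z_-,z_+]$ and $\mathcal L\Phi<0$ elsewhere.

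For $z>-1$ with $z\ne1$, put
\[ W=|1-z^2|^{-\gamma}(\Phi'f-\Phi f'),\quad\text{where $2\gamma=2m+k-3$}. \]
Then $W$ has the sign of $(\Phi/f)'$, $W(0)=0$, and
\[ W'=|1-z^2|^{-\gamma}(1-z^2)^{-1}f\,\mathcal L\Phi. \]
As $z\to\infty$, one has
\[ \Phi/f\to\alpha M_mc^{-m}=(\alpha Q)^{1-m}\ge1,\qquad
z\Phi'/\Phi\to m,\qquad zf'/f\to m. \]
Thus $\Phi'f-\Phi f'=o(z^{2m-1})$, and $W\to0$ because $2\gamma\ge2m-1$.

Say that $W$ is \emph{of type $(+,-)$} on an interval if it is first
nonnegative and then nonpositive, where either part may be empty.
\begin{itemize}
\item On $(-1,0]$, $W$ first decreases and then increases to $0$. So it is of
type $(+,-)$.
\item On $[0,1)$, $W$ first increases from $0$ and then decreases. So it is of
type $(+,-)$, and it is nonnegative if $z_+\ge1$.
\item On $(1,\infty)$, $W$ first decreases and then increases to the limit $0$.
So it is of type $(+,-)$, and it is nonpositive if $z_+\le1$.
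\end{itemize}
By the last two items, $W$ is of type $(+,-)$ on $[0,\infty)$ with $1$ removed.
On each of $(-1,0]$ and $[0,\infty)$, the quotient $\Phi/f$ is therefore
bounded below by the smaller of its limits at the end points. These limits are
$\infty$ at $-1$, $1$ at $0$, and $(\alpha Q)^{1-m}\ge1$ at $\infty$.
\end{proof}

\begin{lemma}\label{lem:exponent}
Suppose $m\ge2$ and $k\ge2$ are integers.

Then $p=\inf\{e^{1/2},(4m)^{(k-1)/(2m)}\}$ is admissible.
\end{lemma}
\begin{proof}
The formula $(\log\Gamma)''(s)=\int_0^\infty te^{-st}(1-e^{-t})^{-1}\ud t$
gives, for $j\ge1$,
\[ \log q_j=\int_0^\infty e^{-jt}\,\frac{\tanh(t/2)}{t}\,(1-e^{-(k-1)t})\ud t
\le\frac{k-1}{2j(j+k-1)}. \]
Logarithmic convexity of $\Gamma$ gives $M_1^2\ge(2\pi k)^{-1}$. As
$M_2=(2k)^{-1}$, also $q_1\le\pi/2$.

Since $p-1\ge\inf\{1/2,(k-1)/(2m)\}$, one obtains
\[ p-1\ge\frac{k-1}{2(m+k-2)}\ge(m-1)\log q_{m-1}. \]
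Hence $\alpha p=1-(p-1)/(m-1)\le1/q_{m-1}$.

Next, $Q^{m-1}=2\prod_{j=1}^{m-1}q_j^j$, so that
\[ (m-1)\log Q\le\tfrac{k-1}{2}\log(4m)\quad\text{and}\quad
(m-1)\log Q\le\log\pi+\tfrac{m-2}{2}. \]
The condition $\alpha Q\le1$ means $1/p\le d$, where
$d=\frac1m+\frac{m-1}{m}Q^{-1}$. By the first bound,
\[ d\ge Q^{-(m-1)/m}\ge(4m)^{-(k-1)/(2m)}. \]
By the second bound, $Q^{-1}\ge e^{-1/2}\big(1-(\log\pi-\frac12)/(m-1)\big)$,
whence
\[ d\ge e^{-1/2}+m^{-1}\big(1-e^{-1/2}(\tfrac12+\log\pi)\big)\ge e^{-1/2}, \]
because $\frac12+\log\pi<1.645<e^{1/2}$.
\end{proof}

\section{The sharp lower bound and the case of equality}\label{sec:main}
The preceding results are now combined. The subcritical bound is also what
forces $|H|$ to be constant when equality holds for the critical power.

\begin{theorem}\label{thm:main}
Suppose $V$ satisfies the general, the density, and the absolute continuity
hypothesis with $U=\R^n$, $m\ge2$, $0<\mu(\R^n)<\infty$,
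\[ l=\sup\{2,n-m\},\qquad p_\ast=\inf\{e^{1/2},(4m)^{(l-1)/(2m)}\},\qquad
p_\ast\le p\le\infty, \]
and, in case $p<m$, $H=H^\perp$ almost everywhere.

Then
\[ m\,\sigma_m^{1/m}\mu(\R^n)^{1/p-1/m}\le\mu_{(p)}(H). \]
For $p>p_\ast$, equality holds if and only if $\mu=\Hm^m\restrict M$ for a
round $m$ dimensional sphere $M$ in an $m+1$ dimensional affine subspace of
$\R^n$.
\end{theorem}
\begin{proof}
The assertion is invariant under homotheties, and round spheres give equality.
By H\"older's inequality, $\mu(\R^n)^{-1/p}\mu_{(p)}(H)$ is nondecreasing in
$p$. For $p\ge m$ the inequality therefore follows from \ref{thm:critical}. For
$p<m$ it suffices to treat $p=p_\ast$.

\medskip\noindent\emph{Step 1: the inequality for $p=p_\ast$.}
Regarding $V$ as a varifold in $\R^{m+2}$ if $n=m+1$, assume $k=l$. Put
$h=|H|/m$ and assume $\int h^p\ud\mu<\infty$. This integral is positive by
\ref{thm:critical}, so after a homothety
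\[ \int h^p\ud\mu=\mu(\R^n). \]
It remains to show that $\mu(\R^n)\ge\sigma_m$. Suppose $\mu(\R^n)<\sigma_m$.

Let $\alpha$, $\beta$, and $c$ be as in \ref{mini:moments}. For
$0<\varepsilon<1$ let $\rho$ be the characteristic function of
$D=\{\xi:1-\varepsilon\le|\xi|\le1\}$. Apply \ref{thm:jacobian} with
$\phi=t(\alpha+\beta h^p)$ for the appropriate constant $t$. Since
\[ \int_\Sigma(\alpha+\beta h^p)\ud\Hm^m\le\mu(\R^n)<\sigma_m,\qquad
\Lm^n(D)\ge\sigma_{n-1}\varepsilon(1-\varepsilon)^{n-1}, \]
one has $t>\varepsilon\kappa=\varepsilon\sigma_{k-1}M_m$ if $\varepsilon$ is
small, by \eqref{eq:kappa}.

At almost every $x$, take $a$ as in \ref{thm:touch}\,(\ref{it:fibre}) and note
that $H\bullet a=0$. Let
$I=\{r>0:(1-\varepsilon)^2\le|a|^2+r^2\le1\}$. Polar coordinates in $\ker S(x)$
give
\[ \phi\le\sigma_{k-1}\int_Ir^{k-1}\,\E\big((g/m+rhY)^+\big)^m\ud r
\le\varepsilon\sigma_{k-1}\,\E\big((g/m+hY)^+\big)^m. \]
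Here the average is an even convex function of $r$, hence nondecreasing for
$r\ge0$, and $\int_Ir^{k-1}\ud r\le\int_Ir\ud r\le\varepsilon$. It follows that
\[ (\alpha+\beta h^p)M_m<\E\big((g/m+hY)^+\big)^m. \]
By \ref{lem:moment} and \ref{lem:exponent}, $g/m>c(1-h^p)$ almost everywhere.
So $\int g\ud\mu>0$, contrary to \ref{lem:laplace}\,(\ref{it:total}).

\medskip\noindent\emph{Step 2: equality implies constant $|H|$ and density
one.}
Suppose equality holds for some $p>p_\ast$. If $p\ge m$, it also holds for the
exponent $m$, and \ref{thm:critical} shows that $H=H^\perp$ almost everywhere.
So Step 1 applies in every case. Equality in H\"older's inequality between the
exponents $p_\ast$ and $p$ then shows that $|H|$ is almost constant. After a
homothety, $|H|=m$ almost everywhere and $\mu(\R^n)=\sigma_m$. Now
\ref{thm:critical} gives $\Hm^m(\Sigma)\ge\sigma_m$, so $\theta=1$ almost
everywhere. Put $\nu=-H/m$.

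\medskip\noindent\emph{Step 3: reduction to codimension one.}
Apply \ref{thm:jacobian} with $\rho$ the characteristic function of
$D=\B(0,1)$ and $\phi=\vol n/\sigma_m=\kappa/n$. At almost every $x$, with $a$
as in \ref{thm:touch}\,(\ref{it:fibre}),
\[ \kappa/n\le\int_{D\cap\partial u(x)}\big((g/m+\nu\bullet\xi)^+\big)^m
\ud\Hm^k\xi,\qquad\partial u(x)\subset a+\ker S(x). \]
Let $P(x)=\{y\in\ker S(x):|y|\le1,\ \nu(x)\bullet y\ge0\}$. The integral of
$(\nu\bullet y)^m$ over $P(x)$ equals $\kappa/n$. So $g(x)\ge0$, and by
\ref{lem:laplace}\,(\ref{it:total}) in fact $g=0$ almost everywhere. The
displayed inequality now forces $a=0$ and, since $\partial u(x)$ is closed,
\[ P(x)\subset\partial u(x)\subset\ker S(x)\quad\text{for $\mu$ almost all
$x$}. \]
In particular $0\in\partial u(x)$ for such $x$, so $u$ is constant on
$\spt\mu$. Consequently, for such $x$,
\begin{equation}\label{eq:support}
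y\bullet(z-x)\le0\quad\text{whenever $y\in\partial u(x)$ and $z\in\spt\mu$}.
\end{equation}
Thus $\spt\mu$ lies in the $m+1$ dimensional affine space
$x+S(x)+\R\nu(x)$.

If $\spt\mu$ lies in an affine subspace and $e$ is normal to that subspace,
then $\delta V(\zeta e)=0$ for all test functions $\zeta$, so $H\bullet e=0$
almost everywhere. Hence one may assume $n=m+1$ from the beginning of this
step. For the same reason, $\spt\mu$ lies in no $m$ dimensional affine
subspace.

\medskip\noindent\emph{Step 4: the convex hull is a ball.}
Now $\nu(x)\in\partial u(x)\subset\R\nu(x)$ for almost all $x$. By
\eqref{eq:support} and the last observation, $\partial u(x)$ contains no
negative multiple of $\nu(x)$. Therefore $\nu(T(\xi))=\xi/|\xi|$ for almost all
$\xi\in D$, and $\nu$ pushes $\mu$ onto $\Hm^m\restrict\Sph^m$.

Let $C$ be the closed convex hull of $\spt\mu$ and $s_C$ its support function.
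By \eqref{eq:support}, $s_C(\nu(x))=x\bullet\nu(x)$ for almost all $x$. The
convex function $s_C$ is thus finite in almost every direction, so $C$ is
compact. Moreover $C$ has interior points, $\mu\le\Hm^m\restrict\Bdry C$, and
$\nu$ is $\mu$ almost everywhere the exterior normal of $C$. Translate so that
$0$ is an interior point of $C$. Evaluating $\delta V$ at the identity map
gives
\[ \int_{\Sph^m}s_C\ud\Hm^m=\int x\bullet\nu(x)\ud\mu\,x=\mu(\R^n)=\sigma_m. \]
The divergence theorem on $C$ gives
\[ (m+1)\Lm^{m+1}(C)\ge\int x\bullet\nu(x)\ud\mu\,x=\sigma_m=(m+1)\vol{m+1}. \]
Urysohn's inequality, see \cite[\S\,7.2]{Schneider}, states that
\[ \Lm^{m+1}(C)\le\vol{m+1}\Big(\sigma_m^{-1}\int_{\Sph^m}s_C\ud\Hm^m\Big)^{m+1}
\]
with equality only for balls. So $C$ is a ball of radius $1$. Comparing total
masses yields $\mu=\Hm^m\restrict\Bdry C$.
\end{proof}
\begin{remark}
Thin spherical shells were used in the same role by Brendle \cite{Brendle}. The
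passage to the convex hull in the case of equality follows Almgren
\cite{Almgren}.
\end{remark}
\begin{remark}
The proof allows $p_\ast$ to be replaced by any exponent which is admissible
for $m$ and $l$. For $m=2$, where $Q=2q_1$, one may take
$2\pi/(\pi+1)<1.52$ in every codimension. If $m=2$ and $n\le4$, then
$q_1=\pi^2/8$ and one may take $2\pi^2/(\pi^2+4)<1.43$.
\end{remark}
\begin{remark}\label{rem:hyp}
Planes and flat discs show that neither finite mass nor absolute continuity can
be omitted. The unit disc even satisfies
\[ \|\delta V\|(\R^n)=m\vol m<m\,\sigma_m^{1/m}\vol m^{1-1/m}. \]
A proof for $p=1$ would therefore have to distinguish concentrated mean
curvature from a boundary, which the estimates used here do not.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{Alberti} G.~Alberti. On the structure of singular sets of convex
functions. \emph{Calc. Var. Partial Differential Equations} 2 (1994), 17--27.
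\bibitem{Allard} W.~K.~Allard. On the first variation of a varifold.
\emph{Ann. of Math.} 95 (1972), 417--491.
\bibitem{Almgren} F.~Almgren. Optimal isoperimetric inequalities.
\emph{Indiana Univ. Math. J.} 35 (1986), 451--547.
\bibitem{Brakke} K.~A.~Brakke. \emph{The motion of a surface by its mean
curvature}. Princeton University Press, 1978.
\bibitem{Brendle} S.~Brendle. The isoperimetric inequality for a minimal
submanifold in Euclidean space. \emph{J. Amer. Math. Soc.} 34 (2021), 595--603.
\bibitem{BE} S.~Brendle and M.~Eichmair. Proof of the Michael--Simon--Sobolev
inequality using optimal transport. \emph{J. Reine Angew. Math.} 804 (2023),
1--10.
\bibitem{CM} J.~S.~Case and D.~Mengesha. The sharp $L^2$-Michael--Simon
inequality. arXiv:2610.12309.
\bibitem{Chen} B.-Y.~Chen. On a theorem of
Fenchel--Borsuk--Willmore--Chern--Lashof. \emph{Math. Ann.} 194 (1971), 19--26.
\bibitem{Federer} H.~Federer. \emph{Geometric measure theory}. Springer, 1969.
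\bibitem{Gaudet} M.~Gaudet. Alexandrov's theorem for integral varifolds and
applications to geometric inequalities. arXiv:2609.20628.
\bibitem{HX} B.-X.~Han and Z.-F.~Xu. Optimal transport and the ABP method in
higher codimension. arXiv:2608.27248.
\bibitem{KS} E.~Kuwert and R.~Sch\"atzle. Removability of point singularities
of Willmore surfaces. \emph{Ann. of Math.} 160 (2004), 315--357.
\bibitem{LL} J.~Li and X.~Li. Minkowski inequality for surfaces.
arXiv:2612.06212.
\bibitem{McCann} R.~J.~McCann. Existence and uniqueness of monotone
measure-preserving maps. \emph{Duke Math. J.} 80 (1995), 309--323.
\bibitem{MW} Mean width and the Minkowski inequality for closed embedded
surfaces. Preprint, arXiv:2612.11337.
\bibitem{Men13} U.~Menne. Second order rectifiability of integral varifolds of
locally bounded first variation. \emph{J. Geom. Anal.} 23 (2013), 709--763.
\bibitem{Menne} U.~Menne. A sharp lower bound on the mean curvature integral
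with critical power for integral varifolds. arXiv:2310.01754.
\bibitem{MS19} U.~Menne and M.~Santilli. A geometric second-order-rectifiable
stratification for closed subsets of Euclidean space. \emph{Ann. Sc. Norm.
Super. Pisa Cl. Sci.} 19 (2019), 1185--1198.
\bibitem{MS73} J.~H.~Michael and L.~M.~Simon. Sobolev and mean-value
inequalities on generalized submanifolds of $R^n$. \emph{Comm. Pure Appl.
Math.} 26 (1973), 361--379.
\bibitem{San20} M.~Santilli. Normal bundle and Almgren's geometric inequality
for integral varifolds of bounded mean curvature. \emph{Bull. Math. Sci.} 10
(2020). arXiv:1903.10379.
\bibitem{San21} M.~Santilli. Second order rectifiability of varifolds of
bounded mean curvature. \emph{Calc. Var. Partial Differential Equations} 60
(2021). arXiv:1907.02792.
\bibitem{San26} M.~Santilli. The optimal isoperimetric inequality for
varifolds. arXiv:2609.24716.
\bibitem{Schneider} R.~Schneider. \emph{Convex bodies: the Brunn--Minkowski
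theory}. Second edition, Cambridge University Press, 2014.
\bibitem{Tsiamis} R.~Tsiamis. The sharp isoperimetric inequality for varifolds
in codimension two. arXiv:2609.22447.
\bibitem{Villani} C.~Villani. \emph{Optimal transport: old and new}. Springer,
2009.
\end{thebibliography}

\end{document}
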